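\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\pE}{\widetilde{\bf E}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\sE}{\mathsf E}
\newcommand{\sA}{\mathsf A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bU}{\boldsymbol U}
\newcommand{\edges}{\operatorname{edges}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Env}{\operatorname{Env}}
\newcommand{\bad}{\operatorname{bad}}
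\newcommand{\balsep}{\textsc{BalancedSeparator}}
\newcommand{\scut}{\textsc{UniformSparsestCut}}

\title{Unbounded Lasserre Integrality Gaps for Graph Partitioning\\ after Linearly Many Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balanced Separator and Uniform Sparsest Cut can be approximated within $O(\sqrt{\log N})$ in polynomial time. It has long been hoped that the Lasserre hierarchy gives a constant factor in subexponential time. The known integrality gaps for linearly many rounds, due to Guruswami, Sinop and Zhou, are at most $1.1$. The recent NP-hardness of every constant factor leaves the question open, because the exponent of that reduction depends on the factor.

We prove that for every constant $K$ both problems have integrality gap at least $K$ after $\Omega_K(N)$ rounds, on unweighted graphs of maximum degree four. Hence no sublinear number of rounds gives a constant-factor approximation. The instances encode random linear equations on double cosets of a finite group that carries two commuting expanding structures.
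\end{abstract}

\section{Introduction}

We study how well semidefinite programs can approximate the two basic problems of graph partitioning.

\begin{definition}
Let $(V,E)$ be a graph on $N$ vertices, and let $\edges(A,V\setminus A)$ count the edges that leave $A$. For $0<\tau\le 1/2$, the $\tau$ vs.\ $1-\tau$ \balsep\ problem is to minimize this count subject to $\tau N\le |A|\le(1-\tau)N$. The case $\tau=1/2$ is Minimum Bisection. The \scut\ problem is to minimize $\edges(A,V\setminus A)/(|A|\,|V\setminus A|)$ over nonempty proper subsets $A$.
\end{definition}

Arora, Rao and Vazirani \cite{ARV} obtained the ratio $O(\sqrt{\log N})$ for both problems, with some loss of balance for the first. Their relaxation has an unbounded integrality gap \cite{DKSV,KM}, recently shown to be almost $\sqrt{\log N}$ \cite{OAIb}. Unbounded gaps survive a slowly growing number of Sherali--Adams rounds \cite{RS}. On the hardness side, a PTAS was excluded under a subexponential-time assumption \cite{AMS}, and constant factors under the Small-Set Expansion Hypothesis \cite{RST}. A recent preprint of OpenAI \cite{OAIa} shows that every constant factor is NP-hard for \scut.

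These results leave room for a constant-factor approximation in time $\exp(N^{\gamma})$ for every $\gamma>0$, with a constant depending on $\gamma$. In particular, the exponent of the reduction in \cite{OAIa} depends on the factor. The natural candidate for such an algorithm is the Lasserre hierarchy \cite{Las}. It achieves a constant factor with $O(r)$ rounds when the $r$th eigenvalue of the normalized Laplacian is bounded away from zero \cite{GS}. Steurer \cite{Ste} made a geometric conjecture that would give a constant factor with $N^\gamma$ rounds on all graphs. Ebrahimnejad and Oveis Gharan \cite{EO} refuted that conjecture, which closes one route to rounding but does not give an integrality gap. For general graphs, Manurangsi and Trevisan \cite{MT} use the hierarchy to obtain the ratio $O(K)$ in time $\exp(N/2^{K^2})N^{O(1)}$. Their algorithm needs linearly many rounds for any constant ratio.

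Lower bounds for that many rounds were first proved by Guruswami, Sinop and Zhou \cite{GSZ}. Starting from the gap for 3-XOR of Grigoriev and Schoenebeck \cite{Gri,Sch}, they obtained a ratio approaching $1.1$ for \balsep\ and a ratio slightly above $1$ for \scut.

\subsection{Our results}

We show that the gap after linearly many rounds is arbitrarily large.

\begin{theorem}[informal]\label{thm:bs}
For every $K$ and every $0<\tau\le1/2$, the $\tau$ vs.\ $1-\tau$ \balsep\ problem has integrality gap at least $K$ after $\Omega(N)$ Lasserre rounds. The SDP solution is an exact bisection.
\end{theorem}

\begin{theorem}[informal]\label{thm:sc}
For every $K$, the \scut\ problem has integrality gap at least $K$ after $\Omega(N)$ Lasserre rounds.
\end{theorem}

Both are unconditional, and both follow from Theorem~\ref{thm:main}, whose graphs are unweighted and have maximum degree four. Thus for every function $r(N)=o(N)$ the $r(N)$-round relaxations have unbounded gap, and the linear number of rounds in \cite{MT} is necessary. The constant in $\Omega(N)$ must tend to zero as $K$ grows. Our proof gives a very poor (tower-type) dependence, and we do not estimate it.

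\subsection{Our techniques}

We begin with random equations in three variables over a large prime field $\F_q$. A \emph{literal} is a statement $x_v=b$. No set of $O(1)$ literals per variable, on average, contains solutions to many of the equations, although the hierarchy regards the system as satisfiable. A similar gap underlies the lower bound for Densest $k$-Subgraph in \cite{BCGVZ}.

A vertex of our graph is a threshold of a sum of many rarely true conjunctions of literals, called \emph{terms}. The terms carry random amplitudes on several scales. We take this type of vertex from \cite{OAIa}, together with the aim of extracting from a cheap cut an order-preserving response to conjunctions. The version we need is Lemma~\ref{lem:env}, and we prove it directly by a martingale argument.

The main difficulty is size. If the terms of a vertex are placed independently, the number of vertices is a large power of the number of variables. For linear size, all terms of a vertex must lie in a bounded region, which we call a \emph{frame}. The equations inside a frame are satisfiable, so a cut could try to use a different solution in each frame.

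We prevent this in two ways. First, a frame is an array of double cosets of a finite group. Left multiplication replaces one row, and right multiplication replaces one column. A vertex uses very few of the rows, so it says almost nothing about its frame. Replacing a column alters few terms, so a cheap cut barely notices it, yet it changes which equations are present. Second, we show that the solution used by the cut cannot be tied to particular terms (Lemma~\ref{lem:popular}, by an entropy inequality) or to particular columns (Lemma~\ref{lem:lists}, by symmetry and a densest-subgraph argument). What remains is a short list of values for each variable, independent of the frame. The random equations admit no such lists.

\section{Lasserre SDPs}

We first fix the form of our SDP solutions. We then construct the frames and the equations from which the reduction starts.

\subsection{Lasserre SDP for graph partitioning problems}

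An \emph{$r$-round bisection solution} for an $N$-vertex graph consists of vectors $\bU_S$, $|S|\le r$, such that $\|\bU_\emptyset\|=1$, the inner product $\langle\bU_S,\bU_{S'}\rangle$ is nonnegative and depends only on $S\cup S'$, and
\[
\sum_v\bU_{\{v\}}=\frac N2\,\bU_\emptyset .
\]
Its \emph{value} is $\sum_{uv\in E}\|\bU_{\{u\}}-\bU_{\{v\}}\|^2$. By \cite[Section 2]{GSZ}, such vectors satisfy the lifted balance constraints. They are therefore feasible for the Lasserre relaxation of \balsep\ for every $\tau$. They are also feasible for that of \scut, with objective $4/N^2$ times the value.

A \emph{level-$D$ pseudo-expectation} on $\F_q^{\cV}$ is a linear functional $\pE$ on the span of the functions of at most $2D$ variables, with $\pE1=1$ and $\pE f^2\ge0$ on the span of the functions of at most $D$ variables. On any $D$ variables it is the expectation under a probability distribution. It \emph{satisfies} an equation if these distributions do.

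\begin{lemma}\label{lem:vectors}
Label each vertex $v$ by a $\{0,1\}$-valued function $f_v$ of at most $s$ variables, with $\sum_vf_v=N/2$ identically. A level-$D$ pseudo-expectation gives a $\lfloor D/2s\rfloor$-round bisection solution of value $\sum_{uv\in E}\pE(f_u-f_v)^2$.
\end{lemma}
\begin{proof}
Take $\bU_S=\prod_{v\in S}f_v$ with the semidefinite inner product $\pE[fg]$. Each inner product is the probability of an event on at most $D$ variables that is determined by $S\cup S'$.
\end{proof}

\subsection{Frames}

Fix a large integer $K$. We use the parameters
\begin{equation}\label{eq:order}
K\ll d\ll m\ll q\ll Q\ll j\ll T\ll M_1\ll R\ll Q'\ll W,
\end{equation}
each sufficiently large in terms of the preceding ones. Here $m$ is odd, $R$ is an odd multiple of $m$, $q$ and $Q$ are prime, and $Q'$ is a power of $Q$. The instances are indexed by the sufficiently large finite fields $\F\supseteq\F_{Q'}$.

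The word \emph{bounded} and the symbols $\Omega,\Theta$ allow dependence on \eqref{eq:order}, but not on $\F$. A quantity is \emph{negligible} if the choice of $T,M_1,R,Q',W,\F$ makes it smaller than any prescribed positive function of $K,\dots,j$.

We need a standard fact on almost commuting projections, in the spirit of \cite{DJ}.

\begin{lemma}\label{lem:proj}
Let $P_1,\dots,P_s$ be orthogonal projections in a finite-dimensional space. Let $P_J$ project onto the intersection of the ranges of the $P_a$, $a\in J$. If $\|P_aP_b-P_{\{a,b\}}\|\le\delta\le1/(2s)$ for all $a,b$, then $\|P_JP_{J'}-P_{J\cup J'}\|\le24s^2\delta$ for all $J,J'$.
\end{lemma}
\begin{proof}
Put $\bar P_a=1-P_a$. By Jordan's decomposition of two projections, $\bar P_a+\bar P_b$ has no eigenvalue in $(0,1-\delta)$. Hence $\bar P_a\bar P_b+\bar P_b\bar P_a\succeq-\delta(\bar P_a+\bar P_b)$, and $D=\sum_{a\in J}\bar P_a$ satisfies $D^2\succeq D/2$. Let $\Pi$ be a product of at most $2s$ of the projections, with index set exactly $J$. Commutators have norm at most $2\delta$, so $\|\bar P_a\Pi\|\le4s\delta$ for $a\in J$. Therefore $\|\Pi-P_J\|=\|(1-P_J)\Pi\|\le2\|D\Pi\|\le8s^2\delta$. Apply this to $J$, $J'$ and $J\cup J'$.
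\end{proof}

Let $\Gamma=\mathrm{SL}_R(\F)$ and let $g$ generate $\F^\times$. We use two cyclic families of elementary subgroups of $\Gamma$. The first is
\[
\Gamma_a=e_{a,a+1}(\F_{Q'}+\F_{Q'}g),\qquad a\in\Z_R .
\]
For the second, view the matrices as $m\times m$ block matrices over $\mathrm{Mat}_{R/m}(\F)$. This ring is generated by $1$, the scalar $g$, the matrix unit $E_{11}$ and a cyclic permutation matrix. Let $U$ be the $\F_Q$-span of these four elements, and put
\[
\Gamma'_i=e_{i,i+1}(U),\qquad i\in[m]\ \text{(indices modulo $m$)}.
\]
Such families define the high-dimensional expanders of Kaufman and Oppenheim \cite{KO}. Passing to a matrix ring, to keep the second family small independently of $R$, is an idea of Kassabov \cite{Kas}. The families have three properties.
\begin{itemize}
\item Each generates $\Gamma$, by the relation $[e_{ab}(u),e_{bc}(u')]=e_{ac}(uu')$.
\item If one member is omitted, the others generate a unipotent group of bounded order. For the second family the bound depends only on $m$ and $Q$, since every block lies in the span of the products of at most $m$ elements of $U$.
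\item In any unitary representation, the averaging projections of the members satisfy the hypothesis of Lemma~\ref{lem:proj}, with $\delta=Q'^{-1/2}$ and $\delta=Q^{-1/2}$ respectively.
\end{itemize}
We recall the proof of the last property \cite{EJ}. Nonadjacent members commute. For adjacent members, with projections $P,P'$, the commutators are central in the group they generate, so we may assume that they act by scalars $\chi(uu')$. If all these scalars are $1$, the projections commute. Otherwise $Pe(u')P=0$ unless $\chi(uu')=1$ for all $u$. These $u'$ form a proper subspace, so $\|PP'P\|\le\delta^2$.

To make all columns alike we take a product over the symmetric group, a device used for expanders by Friedgut and Iluz \cite{FI}. The set of \emph{frames} is $Y=\Gamma^{S_m}$. Put
\[
L_a=(\Gamma_a)^{S_m},\qquad H_i=\{y\in Y:\ y_\varsigma\in\Gamma'_{\varsigma(i)}\text{ for all }\varsigma\in S_m\},
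\]
and write $L_{-a}=\langle L_b:b\ne a\rangle$ and $H_{-i}=\langle H_{i'}:i'\ne i\rangle$. Both families generate $Y$. By telescoping over the factors, they satisfy the hypothesis of Lemma~\ref{lem:proj} with $\delta$ multiplied by $m!$. A permutation $\pi\in S_m$ acts by $(\pi y)_\varsigma=y_{\varsigma\pi}$. It preserves $L_a$ and sends $H_i$ to $H_{\pi(i)}$. Let $\rho\in Y$ be the cyclic permutation matrix in every factor, so that $\rho L_a\rho^{-1}=L_{a+1}$.

A \emph{row} is a coset $L_{-0}y$, and row $a$ of the frame $y$ is $r_a(y)=L_{-0}\rho^{-a}y$. Thus $r_a(y')=r_a(y)$ exactly when $y'\in L_{-a}y$. A \emph{variable} $\var(r,i)$ is the class of a pair (row $r$, column $i\in[m]$) under the identifications
\[
(r,i)\sim(rh,i)\quad(h\in H_{-i}),\qquad (r,i)\sim(\pi r,\pi(i))\quad(\pi\in S_m).
\]
Similarly, let $I=(i_1,i_2,i_3)$ list three distinct columns. A \emph{triple} is the class of $(r,I)$ under $S_m$ and the groups $H_i$ with $i\notin I$. Its variables are the $\var(r,i_c)$. A random variable or triple means the class of a uniform pair.

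Let $\cV$ be the set of variables and $n=|\cV|$. The frame $y$ contains the variables $\Sigma(y)=\{\var(r_a(y),i):a\in\Z_R,\ i\in[m]\}$. The maps $y\mapsto\rho y$ and $y\mapsto\pi y$ only renumber the rows and the columns of this array. We call them the \emph{symmetries}.

\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item[(a)] Each variable lies in boundedly many frames, and $n=\Theta(|Y|)$.
\item[(b)] Each variable has probability at most $2/n$. Apart from triples whose total probability tends to $0$ as $|\F|\to\infty$, all triples have the same probability, which is at least $1/(m!\,|H_{-1}|\,n)$. We call these triples regular.
\item[(c)] There is $\lambda=\lambda(m,Q)$, tending to $0$ as $Q\to\infty$, such that for the variables $v_1,v_2,v_3$ of a random triple, taken in any order,
$|\operatorname{Cov}(f(v_1,v_2),f'(v_3))|\le\lambda\|f\|_2\|f'\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
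Part (a) holds because $L_{-0}$ and $H_{-i}$ have bounded order.

For (b), variables and triples correspond to the orbits on rows of two subgroups of $Y\rtimes S_m$, each of order at most $m!\,|H_{-1}|$. It suffices to show that almost all rows have trivial stabilizer. So consider $(\pi y)h=ly$, where $(h,\pi)\ne1$ and $l\in L_{-0}$ are fixed. If $\pi\neq1$, one coordinate of $y$ is determined by another. If $\pi=1$, some coordinate of $y$ must conjugate a given nontrivial unipotent matrix to a given matrix, and so lies in a fixed coset of a proper subgroup of $\Gamma$. Both events have probability tending to $0$.

For (c), regard both functions as functions of $y$ through $r_0(y)$. Every $H_i$ fixes at least one of them, so Lemma~\ref{lem:proj} applies.
\end{proof}

For $A\subseteq\Z_R$, let $P^A$ average a function of $y$ over left multiplication by $\langle L_b:b\notin A\rangle$. This rerandomizes the frame while keeping the rows in $A$. Let $\xi$ be random data, independent of the uniform frame $y$, that includes a list $A(\xi)$ of independent uniform row indices. The length of the list will always be fixed before $R$.

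A function $\phi(y,\xi)$ is \emph{local} if $P^{A(\xi)}\phi=\phi$. It is \emph{nearly local} if its $L_2$ distance from a local function tends to $0$ as $R$ and the later parameters grow. A local function of $y$ alone is constant. Lipschitz functions of nearly local functions are nearly local.

\begin{lemma}[Sampling]\label{lem:sample}
Let $\xi,\xi'$ be independent data as above, and let $|\phi|\le1$.
\begin{enumerate}
\item[(a)] If $\phi(y,\xi,\xi')$ is nearly local, then so is $\E_{\xi'}\phi$.
\item[(b)] For every $\phi(y,\xi)$, the $L_2$ norm of $P^{A(\xi)\cup A(\xi')}\phi-P^{A(\xi)}\phi$ tends to $0$, uniformly in $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\xi$ and put $P=P^{A(\xi)}$. Let $\phi_{\xi'}$ be any functions of $y$ with $|\phi_{\xi'}|\le1$ that are fixed by $P^{A(\xi)\cup A(\xi')}$. Independent copies $\xi',\xi''$ have disjoint lists with probability tending to $1$. In that case Lemma~\ref{lem:proj} shows that $\langle(1-P)\phi_{\xi'},(1-P)\phi_{\xi''}\rangle$ tends to $0$. Hence $\|(1-P)\E_{\xi'}\phi_{\xi'}\|\to0$ uniformly, which proves (a). For (b), take $\phi_{\xi'}=P^{A(\xi)\cup A(\xi')}\phi$ and note that $\E_{\xi'}\|\phi_{\xi'}-P\phi\|^2=\langle\phi,(1-P)\E_{\xi'}\phi_{\xi'}\rangle$.
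\end{proof}

\subsection{Lasserre gaps for linear equations on frames}

The \emph{density} of a set $\Lambda\subseteq\cV\times\F_q$ of literals is the probability that it contains a random variable paired with a uniform value.

\begin{theorem}\label{thm:lin}
There is a system of at least $n$ equations $x_{v_1}+x_{v_2}+x_{v_3}=b$ over $\F_q$, placed on distinct regular triples, with the following properties.
\begin{enumerate}
\item[(i)] Some pseudo-expectation of level $\Omega(n)$ satisfies every equation.
\item[(ii)] If $\Lambda$ has density $\gamma$, then the number of solutions of a random equation whose three literals all lie in $\Lambda$ has mean at most $2q^2\gamma^3+4/q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $D=q^7$. Sample $Dn$ random triples with uniform right-hand sides. For fixed $\Lambda$, the count in (ii) lies in $[0,q^2]$, and by Lemma~\ref{lem:frames}(c) its expectation is at most $q^2(\gamma^3+2\lambda)$. By Hoeffding's inequality, the sample mean exceeds this by $1/q$ for some $\Lambda$ with probability at most $2^{qn}e^{-2qn}$. So (ii) holds provided that we delete at most half of the equations.

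First delete the equations that are irregular, repeat a variable, or contain a variable occurring in more than $D^2$ equations. Their expected fraction is $O(\lambda+1/D)+o(1)$.

Call a connected set of $s\le s_0=\lambda n/6$ remaining equations \emph{dense} if it has fewer than $1.6s$ variables. Explore such a set in breadth-first order. Each equation after the first is reached through an earlier variable, its parent. The parents appear in order of discovery, so their positions can be chosen in at most $2^{4s}$ ways. At least $0.2s$ of the equations contain a second earlier variable.

For a set $U$ of at most $3s$ variables, let $f_U(v)$ be the probability that a random triple has $v$ in one position and a member of $U$ in another. Lemma~\ref{lem:frames} gives $\sum_{v\in U}f_U(v)\le24\lambda|U|/n$. So at most $72\sqrt\lambda s$ variables $v\in U$ have $f_U(v)>\sqrt\lambda/n$. Take $U$ to be the variables of the dense set. These variables $v$ are then the parents of at most $72\sqrt\lambda sD^2\le0.1s$ equations. Since $f_U$ increases with $U$, at least $0.1s$ steps of the exploration have conditional probability at most $\sqrt\lambda/n$ for a given sample. Every other step has conditional probability at most $6/n$. The expected number of dense sets of size $s$ is therefore at most
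\[
Dn\cdot2^{5s}(6D)^s\lambda^{0.05s}\le Dn\cdot50^{-s}.
\]
Delete all dense sets. With probability at least $3/4$ we have deleted at most half of the equations in total. Two equations on the same triple form a dense set, so the remaining triples are distinct.

Now any $s\le s_0$ equations have at least $0.2s$ variables that occur exactly once, and the construction of \cite{Gri,Sch} applies. Put $D_0=\lfloor s_0/40\rfloor$. A combination of at most $s_0$ left-hand sides with support at most $2D_0$ uses at most $s_0/4$ equations. Call such a linear form $l$ derivable. Its representation is unique, so it has a well-defined right-hand side $b(l)$. For a nontrivial character $\chi$ of $\F_q$, set $\pE\chi(l(x))=\chi(b(l))$ for derivable $l$, and $\pE\chi(l(x))=0$ otherwise. On forms with support at most $D_0$, having a derivable difference is an equivalence relation, and $b$ is additive along it. The moment matrix is thus a direct sum of positive semidefinite blocks of rank one. This proves (i).
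\end{proof}

Fix such a system. Let $\eps$ be the probability that a random triple carries an equation. By Lemma~\ref{lem:frames}(b), $\eps$ has a positive lower bound that depends only on $m$ and $Q$. Let $\eps_{y,I}$ be the fraction of $a\in\Z_R$ for which $(r_a(y),I)$ carries an equation. By Lemma~\ref{lem:sample}(a),
\begin{equation}\label{eq:eps}
\E_y\max_I|\eps_{y,I}-\eps|\ \text{ is negligible.}
\end{equation}

\section{Gaps for \balsep}

In this section we construct a weighted gap instance. The weights are removed in Section~\ref{sec:scut}.

\begin{theorem}\label{thm:weighted}
There is an absolute constant $C_0$ with the following property. For the system above there is an edge-weighted graph, with a probability measure $\nu$ on its vertices and a Boolean function $f_v$ of at most $mR$ variables at each vertex, such that:
\begin{enumerate}
\item[(i)] There are $\Theta(n)$ vertices, each with boundedly many neighbors. All edge weights and all values of $\nu$ are at most a bounded multiple of $1/n$. The vertices come in pairs with equal measure and complementary functions.
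\item[(ii)] The weighted sum of $\pE(f_u-f_v)^2$ over the edges is at most $C_0$.
\item[(iii)] Every cut whose sides both have measure at least $1/K$ has weight greater than $K$.
\end{enumerate}
\end{theorem}

\subsection{Reduction}

Write $\mathcal X_y=\F_q^{\Sigma(y)}$. The vertices are the pairs $(\Sigma,S)$, where $\Sigma=\Sigma(y)$ for some frame and $S\subseteq\F_q^\Sigma$. The function at this vertex is the indicator of $S$. Join two vertices by a \emph{consistency edge} of weight $W/|Y|$ if their sets $\Sigma$ intersect and their functions are equal. The remaining edges lie within frames.

\paragraph{Terms.}
Put $k=dj$. A \emph{position} is a pair $(c,l)\in\{1,2,3\}\times\{0,\dots,k\}$. A \emph{term} $\omega$ consists of
\begin{itemize}
\item a list $I=(i_1,i_2,i_3)$ of distinct columns,
\item a row index $a_{c,l}\in\Z_R$ and a value $b_{c,l}\in\F_q$ for each position, and
\item an amplitude $s\in[-1,1]$.
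\end{itemize}
In a random term these are independent and uniform, except that $a_{1,0}=a_{2,0}=a_{3,0}$. The three positions $(c,0)$ form the \emph{head}.

In the frame $y$, position $(c,l)$ stands for the literal that gives $\var(r_{a_{c,l}}(y),i_c)$ the value $b_{c,l}$. The term is \emph{valid} if the triple $(r_{a_{1,0}}(y),I)$ carries an equation and the head values satisfy it.

For a set $J$ of positions, let $A_J(\omega)\subseteq\mathcal X_y$ be the conjunction of the literals in $J$, and put $p_J=q^{-|J|}$. There is one exception. If $J$ contains the whole head, we put $A_J(\omega)=\emptyset$ for invalid $\omega$, and $p_J=\eps q^{-|J|}$. Let $\star$ be the set of all positions and $p=p_\star$. Always $A_\star\subseteq A_J$.

If $x\in\mathcal X_y$ satisfies the equations of the frame, then
\begin{equation}\label{eq:prob}
\Pr_\omega[x\in A_J(\omega)\mid I]=
\begin{cases}p_J\,\eps_{y,I}/\eps&\text{if $J$ contains the head,}\\ p_J&\text{otherwise.}\end{cases}
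\end{equation}

\paragraph{The measure.}
Put $M_{\ell+1}=M_\ell^3$ and $\alpha_\ell=(TpM_\ell)^{-1/2}$. Draw $2M_\ell$ independent terms at each scale $\ell\in[T]$, and form the function
\[
B=\sum_{\ell=1}^T\alpha_\ell\sum_{w\text{ of scale }\ell}s_w\one_{A_\star(\omega_w)}
\]
on $\mathcal X_y$. Let $\eta=K^{-3}$. The measure $\nu$ is the law of the vertex $(\Sigma(y),\{B>\theta\})$, where $y$ and $\theta\in[-\eta,\eta]$ are uniform. Negating $\theta$ and all amplitudes shows that $\nu$ is invariant under complementation.

At each scale we call $M_\ell$ of the terms \emph{visible} and the others \emph{hidden}. One hidden term per scale is the \emph{probe}. Let $B^-$ be $B$ without the $T$ probes, and let $B^{-i}$ be $B$ without the terms whose list $I$ contains $i$.

\paragraph{The perturbation.}
We define \emph{slots} in stages $\ell=1,\dots,T$. A slot $z$ has a type $J$ and holds an independent random term $\omega_z$. It assigns to each $x\in\mathcal X_y$ two bits, which record membership in $A_\star(\omega_z)$ and in $A_J(\omega_z)$. Let $\Pi_\ell(x)$ be the string of the bits from all stages before $\ell$.

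Stage $\ell$ has a \emph{group} of $N_\ell$ slots of type $J$ for every $J$ and every function $\chi$ from strings of this length to $\{\pm1\}$. A slot $z$ in this group also draws a uniform bit $\iota\in\{0,1\}$, a uniform sign $\varsigma$, and a number $t$. With probability $1/3$ each, $t$ is $0$, is $1$, or is uniform in $(0,1)$. The slot contributes
\[
h_z=\alpha_\ell\Big((1-t)\,\iota\,s_z\one_{A_\star(\omega_z)}+t\,\varsigma\,(\chi\circ\Pi_\ell)\one_{A_J(\omega_z)}\Big).
\]
Let $\Delta_\ell$ be the sum of the $h_z$ over stages $1,\dots,\ell$, and put $B^*=B^-+\Delta_T$. Define
\[
\wt(x)=1+\max_{\ell,\chi,J,I}\ \frac{\#\{z\text{ in group }(\ell,\chi,J):\ \omega_z\text{ has list }I,\ x\in A_J(\omega_z)\}}{N_\ell\,\Pr[I]\,p_J}.
\]
Choose $N_1,N_2,\dots$ in turn so large that, for every $y$ and $x$, the standard deviations of all these ratios sum to at most $1/2$. The total number $n_{\rm sl}$ of slots then depends only on the parameters up to $T$.

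\paragraph{The edges.}
A \emph{comparison} of two functions $B_1,B_2$ joins $\{B_1>\theta\}$ to $\{B_2>\theta\}$ with weight $d\theta$, for $\theta\in[-\eta,\eta]$.

For the \emph{chain} of a function $B_1$, sort $\mathcal X_y$ by decreasing value of $B_1$, breaking ties by an order fixed in advance for each $\Sigma$. Let $S_x$ be the initial segment that ends at $x$. The chain has one edge for each $x$, joining $S_x$ to $S_x\setminus\{x\}$.

We add the following edges. All weights are averaged over a uniform frame and over the other random choices.
\begin{enumerate}
\item[(T0)] An edge of weight $1/\eta$ between $\{B>\theta\}$ and $\{B>\theta'\}$, for independent uniform $\theta,\theta'\in[-\eta,\eta]$.
\item[(T1)] The chain of $B$, with weight $1$ on each edge.
\item[(T2)] With weight $K^6$, the comparison of $B$ with the result of resampling each term independently with probability $K^{-12}$.
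\item[(T3)] With weight $\sqrt m$, the comparison of $B$ with $B^{-i}$ for a uniform column $i$.
\item[(T4)] The chain of $B^*$, with weight $\wt(x)$ on the edge of $x$.
\item[(T5)] For every $\ell$, with weight $\alpha_\ell^{-2}$, the comparison of $B^*$ with $B^-+\Delta_\ell$.
\item[(T6)] For every $\ell$ and every slot $z$ of stage $\ell$, with weight $\alpha_1^{-1/2}$, the comparison of $B$ with
\[
B^z=B^-+(\text{the probe of scale }\ell)+\Delta_\ell-h_z .
\]
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Part (i) follows from the construction and Lemma~\ref{lem:frames}(a). Parts (ii) and (iii) are Lemmas~\ref{lem:complete} and~\ref{lem:sound} below.
\end{proof}

\subsection{Completeness: a good SDP solution}

\begin{lemma}[Completeness]\label{lem:complete}
The weighted sum of $\pE(f_u-f_v)^2$ over the edges is at most an absolute constant.
\end{lemma}
\begin{proof}
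Consistency edges contribute nothing. On each frame, $\pE$ is a distribution on assignments $x$ that satisfy the equations of the frame. Fix such an $x$ for each $y$, and cut the sets $S$ according to whether they contain $x$.

Exactly one edge of each chain is cut, namely that of $x$. So (T1) costs $1$, and (T4) costs $\E\wt(x)\le3$ by \eqref{eq:eps} and \eqref{eq:prob}.

The number $B(x)$ is a sum of independent symmetric variables bounded by $\alpha_1$, and its variance is $\frac23\E_I\eps_{y,I}/\eps$. By \eqref{eq:eps} and the Berry--Esseen theorem, $\Pr[|B(x)|\le\eta]=O(\eta)$. So (T0) costs $O(1)$.

A comparison of $B_1$ with $B_2$ costs at most $|B_1(x)-B_2(x)|$ times its weight. The mean squares of these differences in (T2) and (T3) are $O(K^{-12})$ and $O(1/m)$, so both cost $O(1)$. Finally, (T5) and (T6) together cost at most
\[
\sum_{\ell<T}n_{\rm sl}\,\alpha_{\ell+1}\alpha_\ell^{-2}+n_{\rm sl}(T+n_{\rm sl})\alpha_1^{1/2}.
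\]
This is at most $1$ for large $M_1$, because $\alpha_{\ell+1}=Tp\,\alpha_\ell^3$.
\end{proof}

\subsection{Soundness: a bound for integral solutions}

\begin{lemma}[Soundness]\label{lem:sound}
Every cut whose sides both have measure at least $1/K$ has weight greater than $K$.
\end{lemma}

Suppose that the $\{0,1\}$-valued function $F$ is such a cut, with weight at most $K$. We will construct a set of literals that violates Theorem~\ref{thm:lin}(ii). The letter $C$ denotes constants that depend only on $K$. They do not depend on $d$ until $d$ has been chosen in Lemma~\ref{lem:popular}.

For a function $B_1$ on $\mathcal X_y$, define
\[
G(B_1)=\int_{-\eta}^{\eta}F(\{B_1>\theta\})\,d\theta,\qquad
\mu_{B_1}(x)=\big(F(S_x)-F(S_x\setminus\{x\})\big)\one[|B_1(x)|<\eta].
\]
We have $F(\{B_1>\theta\})=F(\emptyset)+\sum_{x:B_1(x)>\theta}(F(S_x)-F(S_x\setminus\{x\}))$. It follows that $G$ is continuous and piecewise linear, and that
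\begin{equation}\label{eq:grad}
G(B_1+h)-G(B_1)=\int_0^1\langle\mu_{B_1+th},h\rangle\,dt .
\end{equation}
By (T1) and (T4), $\E\|\mu_B\|_1\le K$ and $\E\sum_x\wt(x)|\mu_{B^*}(x)|\le K$. For each of our comparisons, $\E|G(B_1)-G(B_2)|$ is at most $K$ divided by its weight.

At most $K|Y|/W$ consistency edges are cut. So the fraction of frames that meet one tends to $0$ as $W$ grows, and $G(B)$ is a nearly local function of the frame and the terms. We abbreviate $G(B)$ to $G$.

\subsubsection{The response to one term}

Let $\sE_w$ average over the term $w$, and let $\sA_w$ average over its amplitude only. Put $\cN=\prod_w\frac13(1+\sA_w+\sE_w)$. Thus $\cN$ treats each term independently in one of three ways: it keeps it, redraws its amplitude, or redraws it entirely.

Let $\sigma$ be the list of visible terms. For a function $\phi$ of the terms, put
\[
\partial_\ell\phi(\sigma,\omega)=\alpha_\ell^{-1}\big(\E[\phi\mid\sigma,\text{ the probe of scale $\ell$ is }\omega]-\E[\phi\mid\sigma]\big).
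\]
The \emph{response} is $v=v(y,\sigma,\ell,\omega)=\partial_\ell\cN G$. It is nearly local by Lemma~\ref{lem:sample}(a). Write $\int$ for $p^{-1}\E_\omega$. In the next two lemmas $\ell$ is uniform in $[T]$.

\begin{lemma}\label{lem:response}
Let $D_w=\int(v-\sE_wv)^2$ for visible $w$, and let $v^{-i}=\partial_\ell\cN G(B^{-i})$.
\begin{enumerate}
\item[(a)] $\E\int v^2\ge\delta_0$ for some $\delta_0=\delta_0(K)>0$.
\item[(b)] $\E_\ell\int v^2\le1$ for every $y$ and $\sigma$.
\item[(c)] $\E\int(|v|-t)_+^2\le8K/t$ for every $t>0$.
\item[(d)] $\E\sum_wD_w\le1$, and $\E\sum_wD_w^2$ is negligible.
\item[(e)] $\E\int(v-v^{-i})^2\le K/\sqrt m$ for every column $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\phi$ is symmetric in the hidden terms of scale $\ell$. Given $\sigma$, these terms contribute $M_\ell$ orthogonal first-order components to $\phi$, of total squared norm $T^{-1}\int(\partial_\ell\phi)^2$. Hence
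\begin{equation}\label{eq:bessel}
\int(\partial_\ell\phi)^2\le T\,\E[\phi^2\mid\sigma].
\end{equation}
If $\phi$ is symmetric at every scale, the same argument gives $\E_\ell\int(\partial_\ell\phi)^2\le\E[\phi^2\mid\sigma]$. This proves (b). Together with (T3) and the symmetry of the columns, it also proves (e).

For (a), the variance of $F$ under $\nu$ is at least $K^{-1}(1-K^{-1})$. By (T0), the choice of $\theta$ accounts for at most $K\eta/2$ of it. The mean of $G$ in a frame is nearly constant, by Lemma~\ref{lem:sample}(a). Therefore $\E_y\operatorname{Var}[G\mid y]\ge\eta^2/K=K^{-7}$.

Let $G=\sum_SG_S$ be the Hoeffding decomposition in the terms. By (T2),
\[
\E_y\sum_S\big(1-(1-K^{-12})^{|S|}\big)\|G_S\|^2\le K^{-8}.
\]
So the sets with $1\le|S|\le K^{12}$ carry weight at least $K^{-7}/2$. The operator $\cN$ preserves each Hoeffding space, and its eigenvalues there lie between $3^{-|S|}$ and $(2/3)^{|S|}$. Now $\E\int v^2$ is the sum of $\E_y\|\cN G_S\|^2$ over the sets $S$ with exactly one hidden term. By symmetry within the scales, these carry at least a $3^{-|S|}$ fraction of the weight at each size $1\le|S|\le K^{12}$. This proves (a). The same expansion gives $\E\sum_wD_w\le\E_y\sum_S|S|(4/9)^{|S|}\|G_S\|^2\le1$.

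Put $\phi_w=(1-\sE_w)\cN G$. We claim that pointwise
\begin{equation}\label{eq:pointwise}
\sum_w\phi_w^2\le2,\qquad|\phi_w|\le4\alpha_\ell\,\cN\|\mu_B\|_1\quad\text{for $w$ of scale $\ell$}.
\end{equation}
In $\phi_w$, the factor of $\cN$ at $w$ is replaced by $\frac13(1+\sA_w-2\sE_w)$. So $\phi_w$ is the correlation of $G$ with the function that takes the values $1,1,-2$ on the three treatments of $w$. These functions are orthogonal and have squared norm $2$, which gives the first bound. By \eqref{eq:grad}, removing $w$ changes $G$ by at most $2\alpha_\ell\sA_w\|\mu_B\|_1$, which gives the second.

By Jensen's inequality and \eqref{eq:pointwise}, the left side of (c) is at most $2\Pr[4\cN\|\mu_B\|_1>t]\le8K/t$. Finally, \eqref{eq:bessel} gives $D_w\le T\,\E[\phi_w^2\mid\sigma]$. Since $|\phi_w|\le1$, we get $\E\sum_wD_w^2\le2T\,\E\max_wD_w\le8T^2K\alpha_1$, which is negligible.
\end{proof}

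\subsubsection{Sparse envelopes}

If $F$ came from an assignment, it would respond to a term only when every part of the term is true. The next lemma shows that every cheap cut behaves in a similar way, once the frame and the visible terms are fixed.

\begin{lemma}\label{lem:env}
There are nonnegative functions $\load(y,\sigma)$ and $e_J(y,\sigma,\ell,\omega)$, invariant under the symmetries, with $\E\load\le25K$ and the following properties for every $J$.
\begin{enumerate}
\item[(a)] The function $e_J$ depends on $\omega$ only through the set $A_J(\omega)$.
\item[(b)] For all $y,\sigma,\ell,I$ we have $\E_\omega[e_J\mid I]\le p_J\load$. Also $e_J\le p_J\load$ whenever $A_J(\omega)=\emptyset$.
\item[(c)] $\E(|v|-e_J)_+$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
Generate the visible terms of $B^-$ by applying $\cN$ to $\sigma$. This does not change the law of $B^*$. Write $\mu=\mu_{B^*}$. Let $\cF_\ell$ be generated by $y$, $\sigma$ and the data of the stages before $\ell$. For a string $b$, put
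\[
\bar\mu_\ell(b)=\E\Big[\sum_{x:\,\Pi_\ell(x)=b}\mu(x)\ \Big|\ \cF_\ell\Big],\qquad\chi_\ell=\operatorname{sign}\bar\mu_\ell,
\]
with $\operatorname{sign}0=1$. Extend $\chi_\ell$ to longer strings through their prefixes. Let $\mathrm{wr}_\ell=\sum_b(\chi_\ell(b)\bar\mu_{\ell+1}(b))_-$ be the mass of $\bar\mu_{\ell+1}$ that has the wrong sign. By the tower property, $\E\langle\bar\mu_{\ell+1},\chi_\ell\rangle=\E\|\bar\mu_\ell\|_1$. Hence $2\E\mathrm{wr}_\ell=\E\|\bar\mu_{\ell+1}\|_1-\E\|\bar\mu_\ell\|_1$, and summing gives
\begin{equation}\label{eq:wrong}
\frac1T\sum_{\ell}\E\mathrm{wr}_\ell\le\frac K{2T}.
\end{equation}

Fix $\ell$, $J$ and an index in $[N_\ell]$. Let $z$ be the slot with this index in the group $(\ell,\chi_\ell,J)$. The choice of $z$ is $\cF_\ell$-measurable, so the data of $z$ are independent of $\cF_\ell$. Write $\alpha=\alpha_\ell$ and $\omega=\omega_z$, and put
\[
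\bar G(h)=\E[G(B^-+\Delta_\ell-h_z+h)\mid\cF_\ell],\qquad
h^0=\alpha\iota s\one_{A_\star(\omega)},\qquad
h^{\varsigma}=\varsigma\alpha(\chi_\ell\circ\Pi_\ell)\one_{A_J(\omega)}.
\]
The functional $\bar G$ does not depend on the data of $z$. Let $\gamma(t)$ be the conditional mean of $G(B^*)$ given $\cF_\ell$ and the data $(\omega,\iota,\varsigma,t)$ of $z$. Each endpoint $t\in\{0,1\}$ has probability $1/3$, so (T5) gives
\begin{equation}\label{eq:ends}
\E|\gamma(0)-\bar G(h^0)|+\E|\gamma(1)-\bar G(h^\varsigma)|\le3K\alpha^2 .
\end{equation}
The later slots do not depend on $t$. So by \eqref{eq:grad}, $\gamma(1)-\gamma(0)$ is the integral over $t$ of the conditional mean of $\langle\mu,h^\varsigma-h^0\rangle$.

The direction $h^\varsigma-h^0$ is a function of $\Pi_{\ell+1}(x)$ and is bounded by $2\alpha$. Since $A_\star\subseteq A_J$, it has the sign of $\varsigma\chi_\ell$ wherever it is nonzero. Conditioning on $\cF_{\ell+1}$ therefore gives
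\begin{equation}\label{eq:mono}
\E\big(\varsigma(\gamma(1)-\gamma(0))\big)_-\le6\alpha\E\mathrm{wr}_\ell .
\end{equation}
Define
\[
e(\omega)=\alpha^{-1}\big(|\bar G(h^+)-\bar G(0)|+|\bar G(h^-)-\bar G(0)|\big).
\]
It depends on $\omega$ only through $A_J(\omega)$, and it vanishes if that set is empty. Take $\iota=1$ in \eqref{eq:ends} and \eqref{eq:mono}. They show that $\bar G(\alpha s\one_{A_\star})$ lies between $\bar G(h^-)$ and $\bar G(h^+)$, up to an error of mean $\alpha\cdot O(\E\mathrm{wr}_\ell+K\alpha)$. By \eqref{eq:wrong},
\begin{equation}\label{eq:sandwich}
\alpha^{-1}|\bar G(\alpha s\one_{A_\star(\omega)})-\bar G(0)|\le e(\omega)+\text{error},
\end{equation}
where the error has negligible mean when $\ell$ is uniform.

Next we pass to $v$. For a fixed slot $z'$ of stage $\ell$, let $G^{z'}$ be $G(B^{z'})$ averaged over the data of stage $\ell$. It is symmetric in the hidden terms of scale $\ell$. By \eqref{eq:bessel} and (T6),
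\[
\sum_{z'}\E\int(v-\partial_\ell\cN G^{z'})^2\le n_{\rm sl}TK\alpha_1^{1/2}.
\]
This is negligible, so we may replace $v$ by $\partial_\ell\cN G^{z'}$ even for the adaptive choice $z'=z$. For that choice the latter function equals
\[
\frac1{3\alpha}(1+\sA-2\sE)\big[\bar G(\alpha s\one_{A_\star(\omega)})-\bar G(0)\big],
\]
where $\sA$ and $\sE$ act on $\omega$. By \eqref{eq:sandwich}, its absolute value is at most $e+\E_\omega e$, up to a negligible error. Let $e_J$ be $e+\E_\omega e$, averaged over the index of $z$ and the data of the earlier stages. This proves (a) and (c).

For (b), take $\iota=0$. The direction is then bounded by $\alpha\one_{A_J(\omega)}$. For each sign, the event that $\iota=0$, that $\varsigma$ has this sign and that $0<t<1$ has probability $1/12$. Hence, averaging over the index,
\[
\E[e\mid y,\sigma,I]\le12\E\Big[\sum_{x\in A_J(\omega_z)}|\mu(x)|\ \Big|\ y,\sigma,I\Big]+\mathrm{err}
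\le12p_J\E\Big[\sum_x\wt(x)|\mu(x)|\ \Big|\ y,\sigma\Big]+\mathrm{err}.
\]
The second step is the definition of $\wt$. The term $\mathrm{err}=\mathrm{err}_{\ell,J,I}(y,\sigma)$ comes from \eqref{eq:ends} and has mean $O(m^3K\alpha_1)$. Put
\[
\load=24\E\Big[\sum_x\wt(x)|\mu(x)|\ \Big|\ y,\sigma\Big]+2\sum_{\ell,J,I}\mathrm{err}_{\ell,J,I}/p_J .
\]
Then (b) holds, and $\E\load\le25K$ for large $M_1$. No step depends on the numbering of rows or columns, so the functions are invariant under the symmetries.
\end{proof}

\subsubsection{Active terms}

For a constant $\zeta\in(0,1)$, put $u=\min\{1,(|v|-\zeta)_+\}$ and $\Env_J=\{\omega:e_J>\zeta/2\}$. For each $c$, the function $u$ is invariant under permutations of the positions $(c,1),\dots,(c,k)$.

Call $(y,\sigma,\ell,\omega)$ \emph{exceptional} if $u>0$ but some such rearrangement of $\omega$ lies outside some $\Env_J$. By Lemma~\ref{lem:env}(c), this has negligible probability. For a fixed scale $\ell$ and a constant $K'$, define a measure on the triples $(y,\sigma,\omega)$ by
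\[
\mm(Z)=\E_{y,\sigma}\int u^2\,\one_Z\,\one[\load\le K',\ \text{not exceptional}].
\]

\begin{lemma}\label{lem:active}
There are $\zeta,K',\delta>0$, depending only on $K$, and a scale $\ell$ with the following properties.
\begin{enumerate}
\item[(a)] The measure $\mm$ has total mass at least $\delta$ and is supported on valid terms.
\item[(b)] Let $J$ contain all of the head or none of it. Fix $y,\sigma,I$, and let $Z$ be an event that depends only on the positions in $J$. Then the conditional contribution to $\mm(Z)$ is at most $C\Pr[Z]/p_J$.
\item[(c)] At this scale, $\E\int u^2\le C$, the bounds in Lemma~\ref{lem:response}(d) and (e) hold up to a factor $C$, and the exceptional set is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\load\le K'$. Then $\Pr[\Env_J\mid I]\le2K'p_J/\zeta$, and no invalid term lies in $\Env_\star$. In (b), the positions in $J$ and those in its complement $J^c$ are independent given $I$, and $p=p_Jp_{J^c}$. Since $\mm$ is supported on $\Env_{J^c}$, part (b) holds at every scale. In particular, the mass at every scale is at most $C$.

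Start from Lemma~\ref{lem:response}(a), and discard three parts of $\E\int v^2$.
\begin{itemize}
\item The part with $|v|>2t$ is at most $32K/t$, by Lemma~\ref{lem:response}(c).
\item The part with $\load>K'$ is at most $25K/K'$, by Lemma~\ref{lem:response}(b).
\item The part with $|v|\le2\zeta$ is at most $2\zeta\E\int|v|\le52K\zeta$, by Lemma~\ref{lem:env} with $J=\star$.
\end{itemize}
Choose $t,K',\zeta$ so that these sum to at most $\delta_0/2$. On the remainder, $u^2\ge\zeta^2v^2/(4t^2)$. So the mass, averaged over $\ell$, is at least some constant $2\delta>0$. It follows that a fraction $\delta/C$ of the scales have mass at least $\delta$. By Markov's inequality, one of them also satisfies (c). Only constantly many averages are involved, because the quantity in Lemma~\ref{lem:response}(e) is the same for all columns.
\end{proof}

Fix this scale. Also fix $c\in\{1,2,3\}$, and condition the term $\omega$ on $i_c=1$. By the column symmetry, Lemma~\ref{lem:active} remains true, except that the bound on $v-v^{-i}$ is now claimed only for $i\ne1$. That bound loses only a factor $m/(m-1)$, because $S_m$ is transitive on ordered pairs of distinct columns.

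Divide the positions $(c,1),\dots,(c,k)$ into \emph{blocks} $\beta_1,\dots,\beta_d$ of length $j$. A block is an element of $\cU=(\Z_R\times\F_q)^j$. We give $\cU$ the measure $\int_\cU=q^j\E_\beta$, under which the blocks that are true at a given assignment have measure $1$. For $X\subseteq Y\times\cU$, let $|X_y|$ be the measure of its section at $y$, and put $|X|=\E_y|X_y|$. If $X$ is local, meaning that its indicator is, then Lemma~\ref{lem:sample}(a) shows that
\begin{equation}\label{eq:conc}
\E_y\big(|X_y|-|X|\big)^2\ \text{ is negligible.}
\end{equation}

\subsubsection{Removing the dependence on the other terms}

The envelopes depend on $\sigma$. We now find one set of blocks that serves for most $\sigma$. As in Bourgain's theorem on coarse thresholds \cite{Fri}, a response that is rare but stable must depend sharply on individual terms. The $d$ blocks leave no room for such dependence.

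\begin{lemma}\label{lem:popular}
If $d$ is large in terms of $K$, there is a local set $S$ with $|S|\le Cd$ and $\mm(\beta_1\notin S_y)\le\delta/20$.
\end{lemma}
\begin{proof}
For a function $\phi$ of $\omega$, put
\[
\|\phi\|_\beta^2=q^{-j}p^{-1}\E[\phi^2\mid\beta_1=\beta],\qquad\text{so that}\qquad\int_\cU\|\phi\|_\beta^2=\int\phi^2.
\]
For visible $w$, let $u^w$ be obtained from $\sE_wv$ as $u$ is from $v$. Put
\[
f=\min\{1,\|u\|_\beta\},\qquad f^w=\min\{1,\|u^w\|_\beta\},\qquad \delta_w=\|u-u^w\|_\beta .
\]
Then $|f-f^w|\le\delta_w$ and $\int_\cU\delta_w^2\le D_w$.

Let $\mathcal J_w=\{\beta:\delta_w>d^{-1/2}\}$, which has measure at most $dD_w$. Let $n_w(\omega)$ count the blocks of $\omega$ that lie in $\mathcal J_w$. The function $u-u^w$ is symmetric in the blocks, and $n_w/d\le1/d+\one[n_w\ge2]$. Therefore
\begin{equation}\label{eq:jumps}
\int_{\mathcal J_w}\delta_w^2=\int(u-u^w)^2\,\frac{n_w}d\le\frac{D_w}d+\frac{d^4D_w^2}p .
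\end{equation}

Fix $y$ and $\beta$, and put $h=f^2+1/d$ and $h^w=(f^w)^2+1/d$. The function $h^w$ does not depend on the term $w$. Subadditivity of entropy and its variational formula \cite[Chapter 4]{BLM} give
\[
\operatorname{Ent}_\sigma(h)\le\sum_w\E_\sigma\Big[h\log\frac h{h^w}-h+h^w\Big]\le\sum_w\E_\sigma\frac{(h-h^w)^2}{h^w}.
\]
We have $|\sqrt h-\sqrt{h^w}|\le\delta_w$. So the last fraction is at most $9\delta_w^2$ if $\beta\notin\mathcal J_w$, and at most $8d\delta_w^2$ in general. By \eqref{eq:jumps} and Lemma~\ref{lem:active}(c),
\[
\E_y\int_\cU\operatorname{Ent}_\sigma(h)\le17\E\sum_wD_w+\frac{8d^5}p\E\sum_wD_w^2\le C,
\]
with $C$ independent of $d$.

Let $S'=\{(y,\beta):\E_\sigma f^2\ge1/d\}$. Outside $S'$ we have $\E_\sigma h\le2/d$. The integrand in $\operatorname{Ent}(h)=\E[h\log(h/\E h)-h+\E h]$ is nonnegative. So for any $t\in(0,1)$ and large $d$,
\[
\E_{y,\sigma}\big|\{\beta\notin S'_y:\ f\ge t\}\big|\le\frac C{t^2\log(dt^2/2e)} .
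\]
By Lemma~\ref{lem:active}(b), the $\mm$-mass of the terms whose first block is of this kind obeys the same bound, with another $C$. The terms whose first block has $f<t$ have mass at most $Ct^2$, because on the support of $\mm$ that block lies in an envelope of measure at most $C$. Choosing $t$ small and then $d$ large gives $\mm(\beta_1\notin S'_y)\le\delta/30$.

Finally, $\E_\sigma f^2$ is nearly local. So the local set $S=\{P^{A(\beta)}\E_\sigma f^2\ge1/(2d)\}$ contains all but a negligible part of $S'$. Its measure is at most $2d\E\int u^2$.
\end{proof}

\subsubsection{Removing the dependence on the frame}

From now on $d$ is fixed, and constants may depend on it.

\begin{lemma}\label{lem:lists}
There is a set $\Lambda_c\subseteq\cV\times\F_q$ of density at most $C/q$ such that the terms whose literal at $(c,0)$ lies outside $\Lambda_c$ have $\mm$-mass at most $\delta/4$.
\end{lemma}
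\begin{proof}
In this proof $o(1)$ tends to $0$ as $j$ and the later parameters grow, with $m,q,Q$ fixed.

\medskip\noindent\emph{Step 1: a weighted graph on blocks.} Put
\[
\psi_y(\beta,\beta')=\E_\sigma\min\big\{1,\ q^{-2j}p^{-1}\E[u^2\mid\beta_1=\beta,\ \beta_2=\beta']\big\},\qquad
\Psi(X,X')=\E_y\int_{X_y}\int_{X'_y}\psi_y .
\]
The total weight $\Psi$ is at most $C$. By Lemma~\ref{lem:active}(b), the marginal of $\mm$ on $(y,\beta_1,\beta_2)$ has density at most $C\psi$.

Call $h$ a \emph{step} if $h\in H_i$ for some $i\ne1$. A term that avoids column $i$ is the same function in the frames $y$ and $yh$. By the consistency edges, $v^{-i}$ is then the same in both frames, for all but a negligible fraction of $y$. Lemma~\ref{lem:active}(c) and the Cauchy--Schwarz inequality give, for every step $h$,
\begin{equation}\label{eq:stable}
\E_y\int_\cU\int_\cU|\psi_y-\psi_{yh}|\le Cm^{-1/4}.
\end{equation}

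\medskip\noindent\emph{Step 2: a densest subgraph.} For $\kappa>0$, let $\Phi(\kappa)$ be the maximum of $\Psi(X,X)-\kappa|X|$ over local sets $X$. The function $\Phi$ is convex and nonincreasing, and every maximizer has $|X|\le C/\kappa$. Let $\kappa_0$ be a small constant. On $[\kappa_0/2,\kappa_0]$ the slopes of $\Phi$ lie in $[-C/\kappa_0,0]$. By pigeonhole, for a small enough constant $\Delta$ there is $\kappa$ in this interval with
\begin{equation}\label{eq:convex}
\Phi(\kappa-\Delta)+\Phi(\kappa+\Delta)-2\Phi(\kappa)\le\kappa\Delta/8 .
\end{equation}
Let $X$ be a maximizer at $\kappa$. We record three properties of $X$.

Comparing $X$ with $X\cup S$ shows that the pairs in $(S\times S)\setminus(X\times X)$ have weight at most $\kappa|S|$. For small $\kappa_0$, Lemma~\ref{lem:popular} therefore gives
\begin{equation}\label{eq:cover}
\mm(\beta_1\notin X_y)\le\delta/5 .
\end{equation}

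For a step $h$, the set $X^h=\{(y,\beta):(yh,\beta)\in X\}$ is local, because left and right multiplication commute. By \eqref{eq:stable}, its objective is at least $\Phi(\kappa)-Cm^{-1/4}$. The objective is supermodular. Using $X\cup X^h$ at $\kappa-\Delta$ and $X\cap X^h$ at $\kappa+\Delta$, we see that the left side of \eqref{eq:convex} is at least $\Delta|X\triangle X^h|-Cm^{-1/4}$. Since $m$ is large,
\begin{equation}\label{eq:close}
|X\triangle X^h|\le\kappa/4 .
\end{equation}

Finally, removing a local subset $Z\subseteq X$ cannot increase the objective. So
\begin{equation}\label{eq:remove}
\kappa|Z|\le\Psi(Z,Z)+2\Psi(Z,X\setminus Z).
\end{equation}

\medskip\noindent\emph{Step 3: lists that depend on a row.} Let $\phi(y,a,b)$ be the probability over $\sigma$ that the literal with row index $a$, column $1$ and value $b$ lies in $\Env_{\{(c,1)\}}$. Its mean is at most $C/q$, by Lemma~\ref{lem:env}(b). By the cyclic symmetry, $P^{\{a\}}\phi$ is a function of the pair $(r_a(y),b)$ only. Let $\Lambda^0$ be the set of pairs $(r,b)$ at which this function is at least a constant $t>0$. Then $\Lambda^0$ has density at most $C/(tq)$, and it is invariant under the permutations that fix column $1$.

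Let $Z$ consist of the $(y,\beta)\in X$ such that $\beta$ has an entry $(a,b)$ with $(r_a(y),b)\notin\Lambda^0$. The set $Z$ is local, and so is the choice of the first such entry. The exceptional set is negligible, so $\psi_y(\beta,\beta')\le\phi(y,a,b)$ up to an error with negligible integral. By \eqref{eq:remove} and \eqref{eq:conc},
\[
\kappa|Z|\le2\Psi(Z,X)\le2|X|\,\E_y\int_{Z_y}\phi(y,a,b)+o(1).
\]
By locality we may replace $\phi$ here by $P^{A(\beta)}\phi$. By Lemma~\ref{lem:sample}(b) we may then replace it by $P^{\{a\}}\phi$, which is less than $t$. Hence $\kappa|Z|\le2t|X||Z|+o(1)$. As $|X|\le C/\kappa$, a small enough constant $t$ gives $|Z|=o(1)$.

\medskip\noindent\emph{Step 4: lists that depend on a variable.} For $h\in H_{-1}$, let $\bad_h(y,\beta)$ be the fraction of the entries $(a,b)$ of $\beta$ with $(r_a(y)h,b)\notin\Lambda^0$. This is a local function. We claim that if $h$ is a product of $s$ steps, where $s\le|H_{-1}|$, then
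\begin{equation}\label{eq:claim}
\big|X\cap\{\bad_h>sj^{-1/4}\}\big|=o(1).
\end{equation}
Step 3 is the case $s=0$. Assume the claim for $h$, and let $h'$ be a step. Since $\bad_{h'h}(y,\beta)=\bad_h(yh',\beta)$, the bound \eqref{eq:claim} holds with $X^{h'}$ and $\bad_{h'h}$ in place of $X$ and $\bad_h$. By \eqref{eq:close}, the local set $Z=X\cap\{\bad_{h'h}>\gamma\}$ has $|Z|\le\kappa/4+o(1)$ for every $\gamma\ge sj^{-1/4}$.

The weight $\psi_y(\beta,\beta')$ is invariant under all permutations of the $2j$ entries. Under a random permutation, the values of $\bad_{h'h}$ on the two blocks differ by at most $j^{-1/2}$ in expectation. Averaging over $\gamma\in[sj^{-1/4},(s+1)j^{-1/4}]$, we find a value with $\Psi(Z,X\setminus Z)\le Cj^{-1/4}$. Also $\Psi(Z,Z)\le\E_y|Z_y|^2=|Z|^2+o(1)$, by \eqref{eq:conc}. So \eqref{eq:remove} gives
\[
\kappa|Z|\le|Z|^2+o(1).
\]
Together with $|Z|\le\kappa/4+o(1)$, this forces $|Z|=o(1)$ and proves the claim. In particular, the constant error in \eqref{eq:close} does not accumulate from step to step.

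Let $\Lambda_c=\{(r,b):(rh,b)\in\Lambda^0\text{ for all }h\in H_{-1}\}$. This set is invariant under $H_{-1}$ and under the permutations that fix column $1$. So membership depends only on $\var(r,1)$ and $b$, and we may regard $\Lambda_c$ as a set of literals. Its density is at most $C/q$.

The order of $H_{-1}$ is bounded in terms of $m$ and $Q$. We may therefore sum \eqref{eq:claim} over $H_{-1}$. With \eqref{eq:cover} and Lemma~\ref{lem:active}(b), this gives a number $\gamma=o(1)$ such that, outside a set of $\mm$-mass $\delta/5+o(1)$, at most $\gamma j$ literals of $\beta_1$ lie outside $\Lambda_c$.

\medskip\noindent\emph{Step 5: from a block to the head.} Let $J$ consist of the positions of $\beta_1$ and the position $(c,0)$. Fix $y,\sigma$ with $\load\le K'$. In a random term, these positions hold $j+1$ independent and identically distributed literals. By Lemma~\ref{lem:env}, $\Env_J$ is invariant under their permutations and has probability at most $Cq^{-j-1}$.

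Let $Z$ be the part of $\Env_J$ in which the head literal lies outside $\Lambda_c$ and at most $\gamma j$ of the others do. By symmetry,
\[
\Pr[Z]\le\frac{\gamma j+1}{j+1}\,Cq^{-j-1}.
\]
Apply Lemma~\ref{lem:active}(b) to the positions of $\beta_1$ together with the whole head. It gives $\mm(Z)\le C(\gamma+1/j)q^2/\eps=o(1)$. This proves the lemma under the conditioning $i_c=1$. The column symmetry removes the conditioning.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
The set $\Lambda=\Lambda_1\cup\Lambda_2\cup\Lambda_3$ has density at most $C/q$. By Lemmas~\ref{lem:active}(a) and~\ref{lem:lists}, the valid terms with all three head literals in $\Lambda$ have mass at least $\delta/4$.

On the other hand, the head of a random term in a random frame lies on a random triple, and all equations lie on triples of equal probability. By Theorem~\ref{thm:lin}(ii), the head is valid and contained in $\Lambda$ with probability at most $\eps q^{-3}\cdot C/q$. Lemma~\ref{lem:active}(b), applied to the head, now bounds the same mass by $C/q$. Both $C$ and $\delta$ depend only on $K$, so this is a contradiction for large $q$.
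\end{proof}

\section{Gaps for \scut\ and constant-degree instances}\label{sec:scut}

It remains to control cuts with a small side and to remove the weights. The following is our main theorem in full.

\begin{theorem}\label{thm:main}
For every $K_0$ there are $h,c>0$ and infinitely many simple graphs of maximum degree at most $4$ with the following properties, where $N$ is the number of vertices.
\begin{enumerate}
\item[(i)] There is a $\lfloor cN\rfloor$-round bisection solution of value at most $hN$.
\item[(ii)] Every set $A$ with $|A|\le N/2$ has $\edges(A,V\setminus A)\ge K_0h|A|$.
\end{enumerate}
\end{theorem}

On these graphs the gap is at least $\tau K_0$ for $\tau$ vs.\ $1-\tau$ \balsep. For \scut\ the optimum is at least $K_0h/N$ and the SDP value is at most $4h/N$. So Theorems~\ref{thm:bs} and~\ref{thm:sc} follow.

\begin{proof}
Take the instance of Theorem~\ref{thm:weighted} with $K$ large, and modify it in three steps. Whenever we replace a vertex by copies, the copies inherit its function. Edges between copies then cost nothing in the SDP. We write $\operatorname{cut}(A)$ for the weight of the edges leaving $A$.

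\medskip\noindent\emph{Uniform vertex weights.}
Replace each vertex $v$ by $\lceil D_1n\nu(v)\rceil+1$ copies, for a large constant $D_1$. Let $N_1=\Theta(n)$ be the new number of vertices. Join each copy to the first copy by an edge of weight $8K^2/N_1$.

A cut of weight at most $K$ separates at most $N_1/(8K)$ copies from their first copies. The proportions of copies are within $1/K$ of $\nu$ in total variation. By Theorem~\ref{thm:weighted}(iii), every cut with at least $3N_1/K$ vertices on each side therefore has weight greater than $K$.

\medskip\noindent\emph{Small sets.}
Put $h_1=K/N_1$. Let $U$ be a largest set with $|U|\le(1-3/K)N_1$ and $\operatorname{cut}(U)\le h_1|U|$. By the previous step, $|U|<3N_1/K$. Suppose that $A$ is nonempty and disjoint from $U$, with $|A|\le N_1/2$. By maximality, the edges from $A$ to the complement of $A\cup U$ have weight at least $\operatorname{cut}(A\cup U)-\operatorname{cut}(U)>h_1|A|$.

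Add a matching from $U$ into its complement, with weight $h_1$ on each edge. The SDP value grows by at most $3$. Now let $A$ be any set with $|A|\le N_1/2$. If $|A\setminus U|\ge|A|/3$, apply the bound above to $A\setminus U$. Otherwise at least $|A|/3$ matching edges leave $A$. In both cases $\operatorname{cut}(A)\ge h_1|A|/3$.

\medskip\noindent\emph{Unit weights and degree four.}
The graph has at most $D_2N_1$ edges, for a constant $D_2$. Multiply the weights by $D_2N_1$ and round them up. The result is a multigraph of bounded degree, with SDP value at most $(C_0+4)D_2N_1$ and edge expansion at least $D_2K/3$.

There are arbitrarily large cubic graphs whose edge expansion is at least an absolute constant $\gamma_0\in(0,1]$; see \cite{HLW}. Replace every vertex by such a graph on $D_3$ vertices, for a large constant $D_3$, and attach the old edges to distinct vertices. We obtain a simple graph of maximum degree at most $4$ on $N=D_3N_1$ vertices. Put $h_2=D_2K/(3D_3)$, which we may assume is at most $1$.

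Let $|A|\le N/2$. Round $A$ by majority to a union $\bar A$ of the cubic graphs, and let $t$ be the number of vertices moved. Then $t\le\operatorname{cut}(A)/\gamma_0$, and
\[
\operatorname{cut}(A)+t\ge\operatorname{cut}(\bar A)\ge h_2(|A|-t).
\]
Hence $\operatorname{cut}(A)\ge\gamma_0h_2|A|/3$. The SDP value is at most $hN$, where $h=3(C_0+4)h_2/K$. So (ii) holds once $K\ge9(C_0+4)K_0/\gamma_0$.

Complementary vertices have received equally many copies, so the functions at the vertices sum to $N/2$ identically. Each function depends on at most $mR$ variables, and $N=\Theta(n)$. Theorem~\ref{thm:lin}(i) and Lemma~\ref{lem:vectors} now give (i).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AMS} C. Amb\"uhl, M. Mastrolilli and O. Svensson. Inapproximability results for maximum edge biclique, minimum linear arrangement, and sparsest cut. \emph{SIAM J. Comput.} 40(2), 2011.

\bibitem{ARV} S. Arora, S. Rao and U. Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56(2), 2009.

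\bibitem{BCGVZ} A. Bhaskara, M. Charikar, V. Guruswami, A. Vijayaraghavan and Y. Zhou. Polynomial integrality gaps for strong SDP relaxations of Densest $k$-subgraph. \emph{SODA}, 2012.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{DKSV} N. Devanur, S. Khot, R. Saket and N. Vishnoi. Integrality gaps for sparsest cut and minimum linear arrangement problems. \emph{STOC}, 2006.

\bibitem{DJ} J. Dymara and T. Januszkiewicz. Cohomology of buildings and their automorphism groups. \emph{Invent. Math.} 150, 2002.

\bibitem{EO} F. Ebrahimnejad and S. Oveis Gharan. High-dimensional expanders, the sparsest cut problem, and Steurer's conjecture. arXiv:2606.00292, 2026.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Invent. Math.} 179, 2010.

\bibitem{Fri} E. Friedgut, with an appendix by J. Bourgain. Sharp thresholds of graph properties, and the $k$-SAT problem. \emph{J. Amer. Math. Soc.} 12, 1999.

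\bibitem{FI} E. Friedgut and Y. Iluz. Hyper-regular graphs and high dimensional expanders. Preprint, 2020.

\bibitem{Gri} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.

\bibitem{GS} V. Guruswami and A. K. Sinop. Lasserre hierarchy, higher eigenvalues, and approximation schemes for graph partitioning and quadratic integer programming with PSD objectives. \emph{FOCS}, 2011.

\bibitem{GSZ} V. Guruswami, A. K. Sinop and Y. Zhou. Constant factor Lasserre integrality gaps for graph partitioning problems. arXiv:1202.6071; \emph{SIAM J. Optim.} 24(4), 2014.

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.

\bibitem{KM} D. Kane and R. Meka. A PRG for Lipschitz functions of polynomials with applications to sparsest cut. \emph{STOC}, 2013.

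\bibitem{Kas} M. Kassabov. Universal lattices and unbounded rank expanders. \emph{Invent. Math.} 170, 2007.

\bibitem{KO} T. Kaufman and I. Oppenheim. Construction of new local spectral high dimensional expanders. \emph{STOC}, 2018.

\bibitem{Las} J. B. Lasserre. An explicit equivalent positive semidefinite program for nonlinear 0-1 programs. \emph{SIAM J. Optim.} 12(3), 2002.

\bibitem{MT} P. Manurangsi and L. Trevisan. Mildly exponential time approximation algorithms for vertex cover, balanced separator and uniform sparsest cut. \emph{APPROX}, 2018.

\bibitem{OAIa} OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, September 2026. github.com/openai/math.

\bibitem{OAIb} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, September 2026. github.com/openai/math.

\bibitem{RS} P. Raghavendra and D. Steurer. Integrality gaps for strong SDP relaxations of Unique Games. \emph{FOCS}, 2009.

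\bibitem{RST} P. Raghavendra, D. Steurer and M. Tulsiani. Reductions between expansion problems. \emph{CCC}, 2012.

\bibitem{Sch} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.

\bibitem{Ste} D. Steurer. \emph{On the Complexity of Unique Games and Graph Expansion}. PhD thesis, Princeton University, 2010.

\end{thebibliography}
\end{document}
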